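\documentclass[reqno,tbtags,a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CF}{\mathcal{F}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{bell-conj}{Bellows conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The bellows conjecture in non-Euclidean spaces]{A short proof of the bellows conjecture for hyperbolic and small spherical polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

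\begin{document}

\begin{abstract}
Gaifullin proved that a flexible polyhedron with $m$ vertices in the sphere~$\bS^n$ or in the Lobachevsky space~$\Lambda^n$, $n\ge 3$, keeps its volume if all its edges are shorter than $2^{-m^2(n+4)}$. We give a short proof of this theorem, based on the Schl\"afli formula and a computation of residues. The proof also gives more. In~$\bS^n$ it is enough that the edges be shorter than~$\pi/m$, and in~$\Lambda^n$ no restriction on their lengths is needed.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $\X^n$ stands for the sphere~$\bS^n$ of curvature~$1$ or the Lobachevsky space~$\Lambda^n$ of curvature~$-1$. A compact oriented polyhedral hypersurface without boundary in~$\X^n$ or in~$\R^n$ is called a \textit{flexible polyhedron} if its shape can be changed continuously while each face moves as a rigid body. Self-intersections are permitted. The enclosed volume is then counted with multiplicities and is called the \textit{generalized oriented volume}.

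The subject began with Bricard's flexible octahedra~\cite{Bri97}. Connelly~\cite{Con77} found an embedded flexible polyhedron in~$\R^3$, and Gaifullin~\cite{Gai14a} constructed flexible cross-polytopes in $\R^n$, $\bS^n$, and~$\Lambda^n$ for every~$n$. The following conjecture was first stated for~$\R^3$.

\begin{bell-conj}
If $n\ge 3$, then no flexion of a polyhedron in~$\R^n$, in~$\Lambda^n$, or in an open hemisphere of\/~$\bS^n$ changes its generalized oriented volume.
\end{bell-conj}

For~$\R^3$ this is a theorem of Sabitov~\cite{Sab96}, see also~\cite{CSW97}. Gaifullin proved it for all~$\R^n$ in~\cite{Gai14b} and for~$\Lambda^n$ with odd~$n$ in~\cite{Gai15b}. For hemispheres it is false~\cite{Ale97,Gai15a}. However, Gaifullin~\cite[Theorem~1.1]{Gai17} showed that in both~$\bS^n$ and~$\Lambda^n$ it holds for simplicial polyhedra with $m$ vertices whose edges are shorter than $2^{-m^2(n+4)}$. The case of arbitrary polyhedra in~$\Lambda^n$ with even~$n$ is listed as open in~\cite{Gai17,GaIg18}, and we know of no later solution.

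Our purpose is to give a simpler proof of the theorem of~\cite{Gai17}. Since $2^{-m^2(n+4)}<\pi/m$, that theorem is contained in the following one.

\begin{theorem}\label{theorem_main}
Let $n\ge 3$, and consider a simplicial flexible polyhedron in~$\X^n$ with $m$ vertices. If\/ $\X^n=\bS^n$, assume that its edges are shorter than~$\pi/m$. Then its generalized oriented volume does not change during the flexion.
\end{theorem}

The proof in~\cite{Gai17} continues the volume analytically to the complexified configuration space. To bound the continuation, it collapses certain clique complexes by means of special orderings of simplices and estimates of determinants. We need none of these steps. By the Schl\"afli formula, the differential of the volume along an algebraic flexion is a linear combination of logarithmic differentials on a compact Riemann surface, so it suffices to prove that its residues vanish. We show that each residue is a sum of oriented volumes of closed chains in~$\X^{n-2}$, assembled from $(n-2)$-dimensional faces of the polyhedron. A closed chain in~$\Lambda^{n-2}$ has zero volume, and so does a closed chain in~$\bS^{n-2}$ that is too small to cover the sphere.

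Several ingredients come from earlier work. The Schl\"afli formula was combined with complexification in~\cite{Gai15b,GaIg18}, and valuations were applied to the bellows conjecture in~\cite{CSW97,Gai14b}. Closest to our argument is the paper of Gallet, Grasegger, Legersk\'y, and Schicho~\cite{GGLS22}. From a limit at infinity of a flexion in~$\R^3$ they extract a cycle of edges whose signed lengths add up to zero; for suspensions such cycles go back to Connelly~\cite{Con78}. What we add is a version of these cycles in all dimensions and the decomposition of the residue into their volumes.

Section~\ref{section_flex} contains the definitions and the precise form of Theorem~\ref{theorem_main}. In Section~\ref{section_schlaefli} we derive the Schl\"afli formula in a form that allows degenerate faces. The residues are computed in Section~\ref{section_cycles}, and the proof is completed in Section~\ref{section_proof}.

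\section{Cycle polyhedra and their volumes}\label{section_flex}

\subsection{Simplices}
Put $\varepsilon=1$ for~$\bS^n$ and $\varepsilon=-1$ for~$\Lambda^n$, and let
$$
\langle x,y\rangle=\varepsilon x_0y_0+x_1y_1+\dots+x_ny_n.
$$
We use the same \textit{bilinear} product over every field containing~$\R$. The space $\X^n\subset\R^{n+1}$ is given by $\langle x,x\rangle=\varepsilon$, together with $x_0>0$ if $\varepsilon=-1$.

A \textit{simplex} in~$\X^n$ is the radial projection of an affine simplex with vertices in~$\X^n$; all our spherical simplices have edges shorter than~$\pi/2$. The edge lengths determine the Gram matrix of the vertices and vice versa. A simplex is \textit{degenerate} if its vertices are linearly dependent or, equivalently, if this matrix is singular. The integral of any $k$-form over a degenerate $k$-simplex is zero. The orthogonal complement of a non-empty set of points of~$\X^n$ is positive definite.

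\subsection{Polyhedra}
We adopt the general definition of~\cite{Gai17}, which imposes no non-degeneracy conditions. Let $\xi\ne 0$ be an integral $(n-1)$-cycle on the vertex set $\{1,\dots,m\}$, that is, an alternating integer-valued function of $n$ vertices such that
\begin{equation}\label{eq_cycle}
\sum_{u=1}^m\xi(u_1,\dots,u_{n-1},u)=0\qquad\text{for all }u_1,\dots,u_{n-1}.
\end{equation}
Note that $m>n$. The $n$-element sets on which $\xi\ne0$ are called \textit{facets}, and their subsets are called \textit{faces}. Faces with two vertices are \textit{edges}, and faces with $n-1$ vertices are \textit{hinges}.

A \textit{polyhedron} of type~$\xi$ is a collection $A=(a_1,\dots,a_m)$ of points of~$\X^n$. Spanning each facet by a simplex, we obtain a singular cycle in~$\X^n$. The \textit{generalized oriented volume} $\CV(A)$ is the integral of the volume form over any $n$-chain bounded by this cycle; this is the same as the integral of the winding number. When the vertices move, $\CV$ changes by the oriented volume swept out by the cycle. In particular, $\CV$ is continuous. In~$\bS^n$ it is defined modulo the volume of the sphere. (For small polyhedra, \cite{Gai17} uses a continuous real-valued lift of~$\CV$. On a connected set the lift is constant whenever~$\CV$ is.)

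Let $\Sigma$ be the set of all polyhedra of type~$\xi$ with prescribed edge lengths $\ell_{uv}\ge0$. A flexion is a path in~$\Sigma$, so Theorem~\ref{theorem_main} is implied by the following statement.

\begin{theorem}\label{theorem_main2}
Let $n\ge3$. If\/ $\X^n=\bS^n$, assume that $\ell_{uv}<\pi/m$ for all edges. Then $\CV$ is constant on each connected component of\/~$\Sigma$.
\end{theorem}

These hypotheses are assumed from now on. The bound~$\pi/m$ enters through the next lemma.

\begin{lem}\label{lem_zero}
Let $c$ be a $d$-chain of simplices in~$\X^d$, $d\ge1$, whose boundary consists of degenerate simplices. In the spherical case, assume that $c$ has at most $m$ vertices and that its edges are shorter than~$\pi/m$. Then the oriented volume of~$c$ is zero.
\end{lem}

\begin{proof}
In the spherical case, $c$ lies in the union of at most $m$ balls of radius less than~$\pi/m$ centred at its vertices. These balls meet a great circle in arcs of length less than~$2\pi/m$, so $c$ misses a point of~$\bS^d$. The volume form is exact on the complement of a point in~$\bS^d$, and also on~$\Lambda^d$. It remains to apply the Stokes formula.
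\end{proof}

\section{The Schl\"afli formula}\label{section_schlaefli}

Fix a real analytic path~$A(s)$ in~$\Sigma$, defined on an open interval~$I$. We regard the vertices~$a_u$ as vector functions of~$s$, and denote $d/ds$ by a dot. The Gram matrix of every face is constant. Hence so is the $(n-2)$-dimensional volume~$V(\tau)$ of every hinge~$\tau$.

\begin{defin}
The \textit{axis} of a non-degenerate hinge~$\tau$ is the $(n-1)$-dimensional real vector space~$T$ of linear combinations of the functions~$a_v$, $v\in\tau$, with constant real coefficients. A \textit{flag} is a pair $f=(\tau,u)$ such that $\tau$ is a hinge and $\tau\cup\{u\}$ is a non-degenerate facet. We write $\CF(T)$ for the set of flags whose hinge has axis~$T$.
\end{defin}

If $\tau$ has axis~$T$ and $\tau\cup\{u\}$ is a \textit{degenerate} facet, then $a_u\in T$. Indeed, $a_u(s)$ is a linear combination of the~$a_v(s)$, $v\in\tau$, whose coefficients are determined by the Gram matrix.

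Different hinges may have the same axis. We orient each axis, and order the vertices of each non-degenerate hinge~$\tau$ so that they form a positive basis~$a_\tau$ of its axis. The \textit{weight} of a flag $f=(\tau,u)$ is the real number
$$
\mu_f=\xi(\tau,u)V(\tau).
$$

\begin{lem}\label{lem_balance}
For every axis~$T$, we have $\sum_{f\in\CF(T)}\mu_f=0$.
\end{lem}

\begin{proof}
By~\eqref{eq_cycle}, the sum of $\xi(\tau,u)V(\tau)$ over all hinges~$\tau$ with axis~$T$ and all vertices~$u$ is zero. The non-zero terms that do not correspond to flags come from degenerate facets~$\sigma$ with all vertices in~$T$. The terms coming from one such~$\sigma$ add up to $\pm\xi(\sigma)$ times the oriented volume of~$\partial\sigma$ in $T(s)\cap\X^n\cong\X^{n-2}$. This volume is zero by Lemma~\ref{lem_zero}.
\end{proof}

Below we consider only axes that have flags. For $f=(\tau,u)\in\CF(T)$, let $(e_f,N_f)$ be the orthonormal basis of the plane~$T^\perp$ such that
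$$
a_u\in T+\lambda_fe_f,\qquad \lambda_f>0,\qquad \det(a_\tau,e_f,N_f)>0.
$$
Thus $N_f$ is normal to the facet, and $e_f$ is the inner normal to the hinge within the facet. The number~$\lambda_f$ and the determinant depend only on the Gram matrix, so they are constant. The vector~$e_f$ is a constant linear combination of the vertices of the facet, and $N_f$ is a constant multiple of their vector product. Hence the coordinates of~$e_f$ and~$N_f$ are polynomials in those of the vertices.

For each axis~$T$, choose one of its flags and denote the corresponding basis by $(e_T,N_T)$. If $f\in\CF(T)$, then $(e_f,N_f)$ is obtained from $(e_T,N_T)$ by rotation through some angle~$\theta_f(s)$.

\begin{propos}\label{propos_schlaefli}
We have $(n-1)\dot\CV=\pm\sum_f\mu_f\dot\theta_f$, where $f$ runs over all flags.
\end{propos}

This is the classical Schl\"afli formula (see~\cite{Mil94}), adapted to cycles with degenerate faces. The overall sign will play no role.

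\begin{proof}
The derivative~$\dot\CV$ is the flux of the velocity through the facets, and degenerate facets contribute nothing. For a non-degenerate facet~$\sigma$, the vector $N_\sigma=\xi(\tau,u)N_f$ is the same for all its flags $f=(\tau,u)$; it is the normal to~$\sigma$ taken with multiplicity. Since $\langle x,N_\sigma\rangle=0$ for a point~$x$ moving with~$\sigma$, we obtain
$$
\pm\dot\CV=\sum_\sigma\int_\sigma\langle\dot x,N_\sigma\rangle=-\sum_\sigma\Bigl\langle\int_\sigma x\,,\,\dot N_\sigma\Bigr\rangle .
$$
On~$\sigma$ the position vector satisfies $\Delta x=-\varepsilon(n-1)x$. So the divergence theorem gives $\varepsilon(n-1)\int_\sigma x=\sum V(\tau)e_f$, the sum being over the flags of~$\sigma$. Therefore
$$
\pm(n-1)\dot\CV=\sum_f\mu_f\langle e_f,\dot N_f\rangle=\sum_T\sum_{f\in\CF(T)}\mu_f\bigl(\langle e_T,\dot N_T\rangle-\dot\theta_f\bigr).
$$
The terms containing $\langle e_T,\dot N_T\rangle$ cancel by Lemma~\ref{lem_balance}.
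\end{proof}

It is convenient to pass to complex notation. For $f=(\tau,u)\in\CF(T)$, put
$$
w_f=\exp(i\theta_f)=\langle e_f,e_T\rangle+i\langle e_f,N_T\rangle,\qquad p_T=e_T-iN_T,\qquad q_T=e_T+iN_T.
$$
The vectors $p_T$ and~$q_T$ are isotropic and orthogonal to~$T$, and $\langle p_T,q_T\rangle=2$. Moreover,
\begin{gather}
a_u\in T+\tfrac12\lambda_f\bigl(w_f\,p_T+w_f^{-1}q_T\bigr),\label{eq_vertex}\\
\det(a_\tau,p_T,q_T)/(2i)\ \text{ is a positive constant.}\label{eq_det}
\end{gather}

\section{Lattices and zero-sum cycles}\label{section_cycles}

Suppose now that the coordinates of the vertices are also algebraic functions of~$s$. Together with~$s$ they generate a finite extension of~$\C(s)$, which is the field of meromorphic functions on a compact connected Riemann surface~$C$. This field contains all~$w_f$ and the coordinates of all~$p_T$ and~$q_T$.

Fix a point of~$C$ and a local parameter~$t$ at it. Laurent expansion turns our functions into elements of $\K=\C((t))$ and preserves all algebraic identities between them. Put $\CO=\C[[t]]$, and let $k_f\in\Z$ be the order of~$w_f$ at $t=0$. We are going to prove that the residue $\sum_f\mu_fk_f$ of the form $\sum_f\mu_f\,dw_f/w_f$ is zero.

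By a \textit{lattice} we mean the $\CO$-span of a basis of~$\K^{n+1}$ whose Gram matrix belongs to $\mathrm{GL}_{n+1}(\CO)$. One may think of a lattice as a moving frame of reference: it consists of the vectors that stay bounded in this frame as $t\to0$.

\begin{lem}\label{lem_lattices}
The lattices containing an axis~$T$ are exactly
$$
L_{T,k}=\CO T\oplus\CO\, t^kp_T\oplus\CO\, t^{-k}q_T,\qquad k\in\Z.
$$
\end{lem}

\begin{proof}
Clearly, these are lattices. Let $L\supset T$ be any lattice. The Gram matrix of a basis of~$T$ is constant and invertible, so the orthogonal projection onto~$\K T$ maps~$L$ to~$\CO T$. Hence $L=\CO T\oplus L'$, where $L'\subset\K p_T\oplus\K q_T$ has rank~$2$ and its Gram determinant is a unit of~$\CO$. Take the least~$k$ with $t^kp_T\in L'$, and complete this vector to a basis of~$L'$ by a vector $y=\alpha t^kp_T+\beta t^{-k}q_T$. The Gram determinant is~$-4\beta^2$, so $\beta$ is a unit. Since $\langle y,y\rangle=4\alpha\beta\in\CO$, we get $\alpha\in\CO$. Thus $L=L_{T,k}$.
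\end{proof}

The following identity is the heart of the proof. Put
$$
\varphi(T,k)=\sum_{f\in\CF(T)}\mu_f\sgn(k-k_f),\qquad\text{where }\sgn 0=0.
$$

\begin{theorem}\label{theorem_lattice}
For every lattice~$L$, the sum of $\varphi(T,k)$ over all pairs $(T,k)$ with $L_{T,k}=L$ is zero.
\end{theorem}

\begin{cor}\label{cor_residue}
$\sum_f\mu_fk_f=0$.
\end{cor}

\begin{proof}
Choose an integer $M$ with $M\ge|k_f|$ for all~$f$. By Lemma~\ref{lem_balance}, $\varphi(T,k)=0$ for $|k|>M$. Since $\sum_{k=-M}^M\sgn(k-k_f)=-2k_f$, we have
$$
-2\sum_f\mu_fk_f=\sum_{T}\sum_{k\in\Z}\varphi(T,k).
$$
Group the terms on the right according to the lattice~$L_{T,k}$, and apply Theorem~\ref{theorem_lattice}.
\end{proof}

\begin{remark}
Our lattices are points of the Bruhat--Tits building of the orthogonal group over~$\K$, although no property of the building is used. Lemmas~\ref{lem_two_colours} and~\ref{lem_chain} below extend to~$\X^n$ the argument of~\cite{GGLS22}, in which the vertices are coloured according to their limits and no triangle has three colours.
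\end{remark}

We turn to the proof of Theorem~\ref{theorem_lattice}. Fix a lattice~$L$. The quotient $\overline L=L/tL$ is a complex vector space of dimension~$n+1$, and it inherits a non-degenerate scalar product and a determinant. We call a vertex~$u$ \textit{finite} if $a_u\in L$; the class of~$a_u$ in~$\overline L$ is then its \textit{limit}. Otherwise $u$ is \textit{infinite}. In this case $t^ja_u\in L\setminus tL$ for a unique $j>0$, and the line in~$\overline L$ spanned by the class of~$t^ja_u$ is the \textit{direction} of~$u$. Scalar products of vertices of one face are constant, so within each face:
\begin{itemize}
\item the limits of the finite vertices have the same Gram matrix as these vertices;
\item the direction of an infinite vertex is isotropic, and is orthogonal to the limits and directions of the other vertices.
\end{itemize}

Let $D\subset\overline L$ be an isotropic line. The space $D^\perp/D$ is non-degenerate and has dimension~$n-1$. A \textit{sheet} in it is the image of $\X^{n-2}\subset\R^{n-1}\subset\C^{n-1}$ under a linear isometry $\C^{n-1}\to D^\perp/D$. Given~$D$ and a sheet~$\Pi$, we define two sets of vertices:
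\begin{itemize}
\item $R$ consists of the infinite vertices with direction~$D$;
\item $B$ consists of the finite vertices whose limits lie in~$D^\perp$ and project into~$\Pi$.
\end{itemize}
Every face contained in~$B$ is thereby placed in $\Pi\cong\X^{n-2}$ with its original edge lengths.

\begin{lem}\label{lem_two_colours}
Let $\rho\cup\{b,u\}$ be a facet, where $\rho\subseteq B$ is a non-degenerate face with $n-2$ vertices and $u\in R$. Then $b\in B\cup R$.
\end{lem}

\begin{proof}
Suppose that $b$ is infinite. The directions of~$b$ and~$u$ span a totally isotropic subspace in the orthogonal complement of the limits of the vertices of~$\rho$. This complement is non-degenerate and three-dimensional, so the subspace is a line. Hence $b\in R$.

Suppose that $b$ is finite. Then its limit lies in~$D^\perp$; let $y$ be its image in~$D^\perp/D$. The simplex $\rho\cup\{b\}$ has $n-1$ vertices, so we can place a congruent copy of it in~$\Pi$, extending the given position of~$\rho$. Let $y'\in\Pi$ be the vertex corresponding to~$b$. The vectors $y$ and~$y'$ have the same square and the same products with the vertices of~$\rho$, which span a non-degenerate hyperplane in~$D^\perp/D$. Hence $y$ is either~$y'$ or the mirror image of~$y'$ in this hyperplane. The reflection preserves~$\Pi$, because it preserves the real span of~$\Pi$ and fixes the vertices of~$\rho$, of which there is at least one as $n\ge3$. Thus $y\in\Pi$ and $b\in B$.
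\end{proof}

\begin{lem}\label{lem_chain}
Let $c$ be the $(n-2)$-chain in~$\Pi$ in which a hinge $\tau\subseteq B$ has coefficient $\sum_{u\in R}\xi(\tau,u)$. Then the oriented volume of~$c$ is zero.
\end{lem}

\begin{proof}
Up to sign, the coefficient of a non-degenerate face $\rho\subseteq B$ in~$\partial c$ equals
$$
\sum_{u\in R}\,\sum_{b\in B}\xi(\rho,b,u)=\sum_{u\in R}\,\sum_{b\in B\cup R}\xi(\rho,b,u)=\sum_{u\in R}\,\sum_{b=1}^m\xi(\rho,b,u)=0.
$$
The first equality holds because $\xi$ is alternating, the second by Lemma~\ref{lem_two_colours}, and the third by~\eqref{eq_cycle}. Now apply Lemma~\ref{lem_zero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem_lattice}]
Let $L=L_{T,k}$ and $f=(\tau,u)\in\CF(T)$. Denote by~$\bar p$ and~$\bar q$ the classes of~$t^kp_T$ and~$t^{-k}q_T$ in~$\overline L$. By~\eqref{eq_vertex}, the vertex~$u$ is finite if $k=k_f$, has direction~$\C\bar p$ if $k>k_f$, and has direction~$\C\bar q$ if $k<k_f$. Conversely, let $\tau$ be a non-degenerate hinge with finite vertices and axis~$T$, and let $u$ be an infinite vertex with $\xi(\tau,u)\ne0$. Then $T\subset L$ and $a_u\notin T$. Hence $(\tau,u)$ is a flag, and $L=L_{T,k}$ for a unique~$k$ by Lemma~\ref{lem_lattices}. So the sum in the theorem equals
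\begin{equation}\label{eq_sum}
\sum\xi(\tau,u)\sgn(k-k_f)V(\tau),
\end{equation}
taken over all pairs $f=(\tau,u)$ of this kind.

Each such pair determines an isotropic line~$D$, the direction of~$u$. The limits of the vertices of~$\tau$ project to a basis of~$D^\perp/D$ with the Gram matrix of a simplex in~$\X^{n-2}$, so they lie on a unique sheet~$\Pi$. Group the terms of~\eqref{eq_sum} according to $(D,\Pi)$, and consider one group. The formula
$$
\omega(y_1,\dots,y_{n-1})=\frac{\det(y_1,\dots,y_{n-1},x,x')}{i\langle x,x'\rangle}\,,\qquad 0\ne x\in D,\quad x'\notin D^\perp,
$$
defines an alternating form on~$D^\perp/D$ that does not depend on~$x$ and~$x'$. For a pair $f=(\tau,u)$ of our group, take $(x,x')=(\bar p,\bar q)$ if $k>k_f$ and $(x,x')=(\bar q,\bar p)$ if $k<k_f$. By~\eqref{eq_det}, the value of~$\omega$ on the vertices of~$\tau$ is real and has sign $\sgn(k-k_f)$. Therefore $\omega$ is real on the real span of~$\Pi$ and orients~$\Pi$, and the oriented volume of~$\tau$ in~$\Pi$ is $\sgn(k-k_f)V(\tau)$. Since degenerate hinges have zero volume, the terms of our group add up to the oriented volume of the chain~$c$. This is zero by Lemma~\ref{lem_chain}.
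\end{proof}

\section{Proof of the main theorem}\label{section_proof}

\begin{proof}[Proof of Theorem~\ref{theorem_main2}]
The set~$\Sigma$ is semialgebraic. We use two standard facts, see~\cite[Chapter~2]{BCR98}. Any two points of a connected component of a semialgebraic set are joined in it by a continuous semialgebraic path. A semialgebraic function of one variable is algebraic, and is real analytic outside a finite set. Since $\CV$ is continuous, it is therefore enough to prove that $\dot\CV=0$ along a path of the kind considered in Section~\ref{section_cycles}.

The function
$$
h=\sum_f\mu_f\log|w_f|
$$
is harmonic on~$C$ away from the zeros and poles of the~$w_f$. Near any point of~$C$ it differs from $\bigl(\sum_f\mu_fk_f\bigr)\log|t|$ by a harmonic function. By Corollary~\ref{cor_residue}, $h$ extends to a harmonic function on the whole compact surface~$C$, so $h$ is constant. Hence
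$$
\sum_f\mu_f\frac{dw_f}{w_f}=2\,\partial h=0.
$$
Dividing by~$ds$ and returning to the interval~$I$, we obtain $\sum_f\mu_f\dot\theta_f=0$. By Proposition~\ref{propos_schlaefli}, $\dot\CV=0$.
\end{proof}

\end{document}
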